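\documentclass[reqno,centertags,12pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\M}{\mathcal{M}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Rm}{\mathbb{R}}

\title[An energy pump for the Einstein vacuum equations]{An energy pump for the Einstein vacuum equations and the instability of $\mathrm{AdS}_5$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the five-dimensional Einstein vacuum equations with a negative cosmological constant and a reflecting boundary, in the biaxial Bianchi IX symmetry class. For every small $\eps$ we construct smooth data, at distance at most $\eps$ from anti-de Sitter space in the scale critical norm $H^2$, whose evolution forms a trapped sphere in time $O(\eps^{-2})$. We also show that anti-de Sitter space is Cauchy stable in this norm. This proves the AdS instability conjecture in vacuum in dimension five, with smallness measured in $H^2$. The mechanism is a pump: a weak gravitational pulse compresses all much shorter pulses on the same light ray each time it passes through the center.
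\end{abstract}

\maketitle

\section{Introduction}\label{intro}

This paper is concerned with the Einstein vacuum equations with a negative cosmological constant,
\begin{equation}\label{ein}
\operatorname{Ric}(g)=-4g,
\end{equation}
in five space-time dimensions. We work in the biaxial Bianchi IX class of Bizo\'n, Chmaj and Schmidt \cite{BCS}:
\begin{equation}\label{metric}
g=\frac1{\cos^2x}\left(\frac{-c^2dt^2+dx^2}{A}+\frac{\sin^2x}{4}\Big(e^{2B}(\sigma_1^2+\sigma_2^2)+e^{-4B}\sigma_3^2\Big)\right).
\end{equation}
Here $0\le x<\pi/2$, the $\sigma_i$ are the standard left invariant forms on $S^3$, and $A,B,c$ depend on $(t,x)$. Anti-de Sitter space (AdS) corresponds to $A=c=1$, $B=0$. It is the ground state of the theory and the basic space-time of the AdS/CFT correspondence. Light reaches its infinity $x=\pi/2$ in finite time, so a boundary condition is needed there. We impose the usual reflecting condition $B=0$. Then mass is conserved, and gravitational waves return to the center again and again.

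In 2006, motivated in part by the class \eqref{metric}, Dafermos and Holzegel \cite{DH} conjectured that some arbitrarily small perturbations of AdS form black holes when evolved by the vacuum equations with a reflecting boundary. The conjecture does not specify the norm. The minimal requirement, stated in \cite{M2}, is that AdS be Cauchy stable in it, so that small data stay small for a long time. Bizo\'n and Rostworowski \cite{BR1} observed numerically that a self-gravitating scalar field of size $\eps$ collapses in time $O(\eps^{-2})$. Perturbative evidence in vacuum was given in \cite{DHS}, and collapse on the same time scale was found numerically for the metrics \eqref{metric} in \cite{BR2}.

It is useful to compare with what is known in the presence of matter. Moschidis proved the conjecture in spherical symmetry for null dust with an inner mirror \cite{M1}, and for massless Vlasov matter \cite{M2}, with data small in a scale invariant norm of low regularity. He has also announced in lectures a version for a scalar field. The vacuum problem has remained open; see the discussion by Kehle and Moschidis \cite[Section 1.4.1]{KM}. A beam of particles can be kept narrow and steered past the center. A gravitational wave of the form \eqref{metric} has to pass through the center, where the equations are energy supercritical. It also interacts with itself quadratically and leaves a tail.

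We describe a solution by the pair
\[
U=(\psi,\chi),\qquad \psi=B\tan^{3/2}x,\qquad \chi=\psi_t/c .
\]
The functions $A$ and $c$ are recovered from $U$ by integration in $x$, with time normalized by $c(t,\pi/2)=1$. The linearized equation is $\psi_{tt}+H\psi=0$, where
\[
H=-\partial_x^2+q,\qquad q(x)=\frac{35}{4\sin^2x}+\frac{15}{4\cos^2x}.
\]
This operator is essentially self-adjoint in $L^2(0,\pi/2)$ and has eigenvalues $(6+2k)^2$, $k\ge0$ (see \cite{BR2}). Its eigenfunctions are the normal modes. Let $X_k$ be the space with the norm
\[
\|U\|_k^2=\|H^{k/2}\psi\|_{L^2}^2+\|H^{(k-1)/2}\chi\|_{L^2}^2 .
\]
This is the natural $H^k\times H^{k-1}$ norm of the perturbation, and it encodes the boundary condition. The mass of a small solution is comparable to $\|U\|_1^2$, while $\|U\|_2$ is critical for the scaling of the equations near the center. Our main result is the following.

\begin{theorem}\label{th1}
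For every sufficiently small $\eps>0$ there exist initial data $U_0$, whose components are finite sums of normal modes, with $\|U_0\|_2\le\eps$ and the following property. The corresponding solution of \eqref{ein}, \eqref{metric} exists on an interval $[0,T']$ with $T'\le C\eps^{-2}$, and the future Cauchy development of the slice $\{t=T'\}$ contains a trapped three-sphere. The constant $C$ is absolute.
\end{theorem}

The norm satisfies the requirement mentioned above.

\begin{theorem}\label{th2}
There is $\eps_0>0$ such that if $U_0\in X_3$ and $\|U_0\|_2\le\eps\le\eps_0$, then there is a unique solution $U\in C([0,\eps_0/\eps];X_3)$, and $\|U(t)\|_2\le2\eps$ on this interval.
\end{theorem}

\noindent{\it Remarks.} 1. By the Raychaudhuri equation, the outgoing light cone of a trapped sphere never reaches infinity. In this sense a black hole forms. The bound on $T'$ agrees with the numerics of \cite{BR2}.

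\noindent 2. Our data are smooth, but we claim no smallness above the critical norm. Solutions are constructed in $X_3$, which makes the metric $C^2$ away from the center; we do not discuss propagation of higher regularity. The four-dimensional vacuum problem, where no reduction like \eqref{metric} exists, is not addressed.

\noindent 3. The mechanism resembles the energy pump of Kiselev and Nazarov \cite{KN} for the SQG equation. There a controlled shear flow creates small scales in a weak perturbation. The effect is detected by the sign of a quadratic form, and the errors are handled by interpolating between a low and a high norm. Here the shear is $c_x$, the gradient of the speed of light. A pulse of amplitude $a$ increases the logarithmic compression of much shorter waves by $a^2$ times a positive quantity, and then becomes part of the pump for the next pulse.

\noindent 4. Several ideas are borrowed. A hierarchy of thinner and thinner beams, the last of which collapses, is the scheme of Moschidis \cite{M1,M2}; see also the heuristics in \cite{DFLY}. The separation of a concentrating wave from a fixed background follows Bahouri and G\'erard \cite{BG}. The use of a large blueshift to trap a weak pulse goes back to Christodoulou \cite{Chr}.

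\section{The Proof}\label{proof}

\subsection{The equations}
Put $s=\sin x$, $\rho=\sin x\cos x$, and
\begin{gather*}
\varphi=B_x\tan^{3/2}x=\psi_x-\frac{3\psi}{2\rho},\qquad DU=(\chi,-H\psi),\\
P(B)=\tfrac13\big(3-4e^{-2B}+e^{-8B}\big)=8B^2+O(B^3).
\end{gather*}
Note that $P\ge0$. Define the mass function $M$ by $A=1-Ms^{-2}\cos^4x$. Equations \eqref{ein} reduce to
\begin{align}
M_x&=2A(\chi^2+\varphi^2)+2s^{-2}\tan^3x\,P(B),\qquad M(t,0)=0,\label{eqM}\\
c_x&=\kappa c,\qquad \kappa=\frac2A\Big((1+s^2)\cot^3x\,M-\cot x\,P(B)\Big),\label{eqc}\\
U_t&=cDU+(0,\;c_x\varphi-cG\psi),\qquad G=\frac1{s^2}\Big(\frac{P'(B)}{2AB}-8\Big),\label{eqU}
\end{align}
together with $M_t=4Ac\chi\varphi$. These are equations (4)--(9) of \cite{BR2}, with $c=Ae^{-\delta}$. Let $\varpi=2s^{-2}\cos^4x\,(\chi^2+\varphi^2)$. By \eqref{eqM}--\eqref{eqU}, the function $M_t-4Ac\chi\varphi$ is annihilated by $\partial_x+\varpi$ and vanishes at $x=0$, so the last equation holds automatically. Equation \eqref{eqM} is linear in $M$ and gives $M\ge0$. Also $\partial_x\log(c/A)=\varpi$, so $c\le A\le1$.

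We write $\|\cdot\|$ for the norm in $L^2(0,\pi/2)$ and use the pointwise quantities
\[
|f|_j=\sum_{i\le j}\rho^{\,i-j}|\partial_x^if|,\qquad u_0=|\psi|,\qquad u_j=|U|_j=|\psi|_j+|\chi|_{j-1}.
\]
Similarly $\bar u_j$, $w_j$, $z_j$ correspond to pairs $\bar U$, $W$, $Z$. We have $u_j\le\rho u_{j+1}$ and $|\partial_xu_j|\lesssim u_{j+1}$. For $x<y$ the Green function of $H$ is comparable to $\sin^{7/2}x\,\cos^{-3/2}x\,\sin^{-5/2}y\,\cos^{5/2}y$. Hence Hardy's inequalities give
\begin{equation}\label{ell}
\|s^{-\gamma}|\psi|_2\|\lesssim\|s^{-\gamma}H\psi\|,\qquad 0\le\gamma<2 .
\end{equation}
Taking $\gamma=0,1$, and then integrating the derivatives of $u_1^2/\rho$ and $u_1^2/s^3$, we get
\begin{equation}\label{hardy}
\begin{gathered}
\|u_k\|\asymp\|U\|_k\quad(k=1,2),\qquad \|u_3\cos x\|\lesssim\|U\|_3,\\
u_1\lesssim\rho^{1/2}\|U\|_2,\qquad u_1\lesssim s^{3/2}\|U\|_3 .
\end{gathered}
\end{equation}

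Let $\beta(U)=\sup\rho^{-1/2}u_1$. If $\beta\le1$, then $|B|\lesssim\beta$ and $M\lesssim\int_0^xu_1^2\lesssim\beta^2s^2$. Fix an absolute $\beta_0\in(0,1)$ such that $\beta\le\beta_0$ implies $A\ge1/2$ and $|\kappa|\le\cot x$. From now on a \emph{solution} is a solution of \eqref{eqM}--\eqref{eqU} that is continuous in $X_3$ and has $\beta<\beta_0$. Its $X_2$ norm may be large. Since $\int|\kappa|\lesssim\int s^{-2}u_1^2$, we always have
\begin{equation}\label{clow}
c\ge\exp(-C\|U\|_2^2).
\end{equation}
The equations are reversible, so the estimates below hold in both time directions.

\subsection{A linear estimate}
On a given time interval, set
\begin{align*}
\|U\|_{Y_1}&=\sup_t\|U\|_1+\|\rho^{-3/2}u_0\|_{L^2_{t,x}}+\sup_{0<\ell<1}\ell^{1/2}\|(s+\ell)^{-1}u_1\|_{L^2_{t,x}},\\
\|U\|_{Y_k}&=\sup_t\|U\|_k+\|s^{-3/2}u_{k-1}\|_{L^2_{t,x}},\qquad k=2,3 .
\end{align*}
Splitting the integrals at $s=\ell$, we obtain for $0<\ell<1$
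\begin{equation}\label{interp}
\|U\|_{Y_2}^2+\ell^{-1}\iint s^{-2}u_1^2\,dx\,dt\lesssim\ell^{-2}\|U\|_{Y_1}^2+\ell^2\|U\|_{Y_3}^2 .
\end{equation}

\begin{lemma}\label{linear}
Let $0<c\le1$ be a continuous function with $|c_x|_1$ bounded. Let $k\in\{1,2,3\}$, and let $U\in C([0,T];X_k)$ solve $U_t=cDU+F$. Put $\mathcal C_1=0$ and $\mathcal C_k=\sum_{i<k}|c_x|_iu_{k-i}$ for $k=2,3$. Then $|\frac d{dt}\|U\|_k|\lesssim\|F\|_k+\|\mathcal C_k\|$. If moreover $T$, $1/c$ and $\int\|c_x\|_{L^\infty}dt$ are at most $R$, then
\[
\|U\|_{Y_k}\le C(R)\Big(\|U(0)\|_k+\int_0^T\big(\|F\|_k+\|\mathcal C_k\|\big)\,dt\Big).
\]
\end{lemma}

\begin{proof}
The operator $cD$ is skew-symmetric in $X_1$. The pair $DU$ solves the same equation as $U$, with source $DF-(0,[H,c]\chi)$. Using this once or twice gives the first assertion. By Galerkin approximation with normal modes it also gives solvability in $X_1$ and $X_2$, and by duality, uniqueness in $L^\infty_tX_1$.

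Let $k=1$. By density we may assume that $U$ takes values in $X_2$. Consider the Morawetz form
\[
\J=-\int p\,\chi\psi_x\,dx,\qquad p=3\cos2x+\frac{x}{x+\ell}.
\]
Integration by parts gives
\[
\frac{d\J}{dt}=\frac12\int c\Big(p_x(\psi_x^2+\chi^2)-(pq)_x\psi^2\Big)dx+O\big(\|c_x\|_{L^\infty}\|U\|_1^2+\|F\|_1\|U\|_1\big).
\]
Uniformly in $\ell$, we have $p_x=\ell(x+\ell)^{-2}+O(1)$, $-(pq)_x\ge\rho^{-3}-C\rho^{-2}$ and $|\J|\lesssim\|U\|_1^2$. This proves the case $k=1$.

For $k=2$, apply this case to $DU$. It bounds $\sup\|U\|_2$ and $\|s^{-3/2}\chi\|_{L^2_{t,x}}$. With $p=(s+\theta)^{-3}$, $\theta>0$, we have $|\int p\psi\chi|\lesssim\|U\|_2^2$ and
\[
\frac d{dt}\int p\psi\chi\le\int cp\Big(\chi^2-\frac12\psi_x^2-\Big(q-\frac9{2s^2}\Big)\psi^2\Big)+C\|c_x\|_{L^\infty}\|U\|_2^2+C\|F\|_2\|U\|_2 .
\]
Since $q-9/(2s^2)\gtrsim\rho^{-2}$, it remains to integrate in time and let $\theta\to0$. For $k=3$, apply the case $k=2$ to $DU$ and use \eqref{ell} with $\gamma=3/2$.
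\end{proof}

\subsection{Nonlinear estimates}
For $k=2,3$ define
\[
m_k=\|c^{1/2}s^{-3/2}u_{k-1}\|,\qquad \M_T(U)=\int_0^Tm_2^2\,dt .
\]
The quantity $\M_T$ controls the solution.

\begin{lemma}\label{apriori}
Let $U$ be a solution on $[0,T]$, and let $T+\M_T(U)+\|U(t_0)\|_2\le R$ for some $t_0\in[0,T]$. Then
\[
1/c\le C(R),\qquad\int_0^T\|c_x\|_{L^\infty}dt\le C(R),\qquad\|U\|_{Y_k}\le C(R)\|U(t_0)\|_k\quad(k=2,3).
\]
\end{lemma}

\begin{proof}
Since $|\kappa|\le\cot x$, the function $cs^{-3}$ decreases and $|c_x|\le c/s$. Integrating from $x=0$, we find
\begin{equation}\label{point}
cM\lesssim s^3m_2^2,\qquad c^{1/2}u_{k-2}\lesssim s^2m_k,\qquad c^{1/2}u_1^2\lesssim s^{3/2}m_2\|U\|_2 .
\end{equation}
Next, $|B|_i\lesssim u_i\cot^{3/2}x$ and $|A|_1+|B|_1\lesssim1/\rho$. By \eqref{eqM}, $|M|_i\lesssim\rho^{-i}M+u_1u_i$ for $i=1,2$. The chain rule now gives
\begin{equation}\label{coef}
\begin{gathered}
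|\kappa|\lesssim M\cot^3x+u_0^2\cot^4x,\qquad |\kappa|_i\lesssim\rho^{-i}M\cot^3x+s^{-3}u_1u_i\quad(i=1,2),\\
|G|_i\lesssim\rho^{-i}M\cot^4x+s^{-7/2}u_i\quad(i=0,1,2).
\end{gathered}
\end{equation}
In particular $\|c_x\|_{L^\infty}\lesssim m_2^2$. Also $|\kappa|_1\lesssim\rho^{-2}$, so $|cf|_i\lesssim c|f|_i$ for $i\le2$.

Apply Lemma \ref{linear} to \eqref{eqU}. We have $\|F\|_k+\|\mathcal C_k\|\lesssim\|S_k\|$, where
\begin{align*}
S_k&=c\sum_{i<k}\big(|\kappa|_iu_{k-i}+|G|_iu_{k-1-i}\big)\\
&\lesssim m_2^2u_k\cos x+cs^{-3}u_1^2u_{k-1}+cs^{-7/2}\sum_{i<k}u_iu_{k-1-i}.
\end{align*}
By \eqref{hardy} and \eqref{point},
\begin{equation}\label{Sk}
\|S_k\|\lesssim m_2^2\|U\|_k+(1+\|U\|_2)m_2m_k .
\end{equation}
If we instead insert $u_1\lesssim s^{3/2}\|U\|_3$ and $M\lesssim s^4\|U\|_3^2$ in \eqref{coef}, we see that $\sup|c_x|_1$ and $\|S_3\|$ are bounded in terms of $\|U\|_3$. So Lemma \ref{linear} does apply, and the $Y_k$ norms are finite.

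The first assertion of that lemma gives
\begin{equation}\label{E2}
\Big|\frac d{dt}\|U\|_2\Big|\lesssim m_2^2(1+\|U\|_2).
\end{equation}
Thus $\|U\|_2\le C(R)$, and \eqref{clow} bounds $1/c$. Divide $[0,T]$ into $C(R)$ intervals on which $\int m_2^2$ is small enough in terms of $R$. On each of them the contribution of \eqref{Sk} to the $Y_k$ estimate is absorbed by the left-hand side.
\end{proof}

We also need to compare two solutions $U$ and $\bar U$, with $X_2$ norms at most $R$. Bars refer to $\bar U$, and $\Delta$ denotes the difference of corresponding quantities. Let $W=U-\bar U=(\eta,\zeta)$, $e_j=\bar u_j+w_j$, and
\[
\Lc W=W_t-\bar cDW-(0,\bar c_x\eta_x).
\]
Subtracting the equations \eqref{eqM}, we get
\[
(\partial_x+\varpi)\Delta M=2\bar A\,\Delta(\chi^2+\varphi^2)+2s^{-2}\tan^3x\,\Delta P(B)=L_{\bar U}W+O(w_1^2).
\]
Here $L_{\bar U}W$ is a linear combination of $\eta_x$, $\eta/\rho$, $\zeta$, whose coefficients depend only on $\bar U$ and are $O(\bar u_1)$. The integrating factor is monotone, so the second mean value theorem gives
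\begin{equation}\label{dM}
|\Delta M(x)|\lesssim\sup_{x'\le x}\Big|\int_0^{x'}L_{\bar U}W\Big|+\int_0^xw_1^2\lesssim\int_0^xe_1w_1 .
\end{equation}
From the definitions,
\begin{equation}\label{dk}
\begin{gathered}
|\Delta\kappa|\lesssim s^{-3}|\Delta M|+s^{-4}e_0w_0,\qquad|\Delta c(x)|\lesssim\int_x^{\pi/2}|\Delta\kappa|,\\
|\Delta G|\lesssim s^{-4}|\Delta M|+s^{-7/2}w_0 .
\end{gathered}
\end{equation}
Since
\[
\Lc W=\Delta c\,DU+\Big(0,\;\varphi\,\Delta c_x-\psi\,\Delta(cG)-\Big(\frac{3\bar c_x}{2\rho}+\bar c\bar G\Big)\eta\Big),
\]
it follows that
\begin{equation}\label{dpoint}
|\Lc W|_1\lesssim\big(|\Delta c|+s^{-2}|\Delta M|\big)e_2+s^{-7/2}e_0w_0+s^{-4}\bar Mw_0 .
\end{equation}
On an interval $(0,\theta)$, each of the four quantities
\[
\sup s^{-2}|\Delta M|,\qquad\int s^{-3}|\Delta M|,\qquad\sup s^{-3}e_0w_0,\qquad\int s^{-4}e_0w_0
\]
is at most $C\int_0^\theta s^{-2}e_1w_1$. The product of the last two bounds $\int s^{-7}e_0^2w_0^2$. Therefore, for every $\theta\in(0,1)$,
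\begin{equation}\label{diff}
\|\Lc W\|_1+\|\Delta c\|_{L^\infty}\le C(R)\int_0^\theta s^{-2}e_1w_1\,dx+C(R,\theta,\|\bar U\|_3)\sup_x\big(|\Delta M|+|\eta|\big).
\end{equation}
If both solutions are bounded in $X_3$, the right-hand side is $O(\|W\|_1)$.

These bounds give the local theory in the usual way. In the iteration, $c$ and the last term of \eqref{eqU} are computed from the previous iterate. For a short time the iterates are bounded in $X_3$, by \eqref{coef} and the observation after \eqref{Sk}. They contract in $X_1$, by \eqref{dM}--\eqref{diff}. So data in $X_3$ with $\beta<\beta_0$ launch a unique solution, for a time depending only on $\|U_0\|_3$ and $\beta_0-\beta(U_0)$. By Lemma \ref{apriori}, it continues as long as $\M_T$ stays bounded and $\beta$ stays away from $\beta_0$.

We shall use the following form of continuous dependence.

\smallskip
\noindent(S) \emph{Let $U$ be a solution on $[0,T]$. Let the data $U^i(t_0)$ be bounded in $X_3$ and converge to $U(t_0)$ in $X_1$. Then for large $i$ the solutions $U^i$ exist on $[0,T]$, are bounded in $X_3$, and converge to $U$ in $X_1$ uniformly in $t$.}

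\smallskip
\noindent Indeed, as long as $\|U^i\|_3$ is below any fixed constant, \eqref{diff} gives convergence in $X_1$. Then $\beta$ and $m_2$ converge by interpolation, and Lemma \ref{apriori} gives a bound in $X_3$ that is independent of that constant.

\begin{proof}[Proof of Theorem \ref{th2}]
As long as $t\le1$ and $\M_t\le1$, Lemma \ref{apriori} gives $\|U\|_{Y_2}\le C\eps$, and hence $\M_t\le C\eps^2$ and $\beta\le C\eps$. So the solution exists on $[0,1]$, and \eqref{E2} shows that $\|U(t)\|_2\le\|U_0\|_2+C\eps^2$ there. This can be repeated at least a constant multiple of $1/\eps$ times before the norm reaches $2\eps$.
\end{proof}

\subsection{Short perturbations}
Call a solution $\bar U$ on $[0,T]$ an \emph{$R$-background} if
\[
\sup_t\beta(\bar U)<\beta_0/2,\qquad T+\M_T(\bar U)+\|\bar U(0)\|_2\le R .
\]
We perturb it by a wave of amplitude $a$ and length $\ell$. Below, $o(1)$ refers to the limit $\ell\to0$ with $\bar U$ and $a$ fixed, at a rate that may depend on both. It is essential that the constants $C(R)$ and $a_0(R)$ do not depend on $\|\bar U\|_3$.

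\begin{lemma}\label{short}
Let $\bar U$ be an $R$-background, $t_0\in[0,T]$ and $0<a\le a_0(R)$. Suppose that
\[
\|W^0_\ell\|_1\le a\ell,\qquad\|W^0_\ell\|_3\le a/\ell,\qquad \ell^{-1}W_\ell^0\rightharpoonup0\ \text{ weakly in }X_1 .
\]
Then for small $\ell$ the solution $U=\bar U+W$ with $W(t_0)=W^0_\ell$ exists on $[0,T]$, has $\sup_t\beta(U)<\beta_0/2$, and satisfies
\begin{equation}\label{shortest}
\|W\|_{Y_k}\le C(R)a\ell^{2-k}\quad(k=1,2,3),\qquad\int_0^T\big(\|\Lc W\|_1+\|\Delta c\|_{L^\infty}\big)dt\le C(R)a^2\ell .
\end{equation}
\end{lemma}

\begin{proof}
We argue forward in time. Let $[t_0,T_\ell]$ be the maximal interval on which $\|W\|_{Y_1}\le La\ell$ and $\|W\|_{Y_2}\le\beta_1$. Here $L=L(R)\ge2$ will be chosen, and $\beta_1$ is an absolute constant so small that $\beta(U)\le3\beta_0/4$. All norms are taken over this interval. Lemma \ref{apriori}, applied to $\bar U$ and then to $U$, gives $\|W\|_{Y_3}\le C(R)a/\ell$ for small $\ell$. By \eqref{interp},
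\begin{equation}\label{boot}
\|W\|_{Y_2}\le C(R)La,\qquad\iint s^{-2}w_1^2\le C(R)L^2a^2\ell .
\end{equation}

We claim that $W/\ell$ tends to zero weakly. By \eqref{dM}--\eqref{dpoint}, $\ell^{-1}|\Lc W|_1$ is bounded in $L^\infty_tL^2(\theta,\pi/2)$ for each $\theta>0$. So every sequence $\ell\to0$ has a subsequence along which $T_\ell$ converges and $W(t)/\ell\rightharpoonup Z(t)$ in $X_1$ for each $t<\lim T_\ell$. We have $Z(t_0)=0$. For fixed $t$, both $\eta/\ell$ and $\ell^{-1}\int_0^xL_{\bar U}W$ converge uniformly in $x$, while $\int w_1^2=O(\ell^2)$. Hence, by \eqref{dM} and \eqref{dk},
\[
\limsup_{\ell\to0}\ \ell^{-1}\sup_{x>\theta}\big(|\Delta c|+s^{-2}|\Delta M|\big)\lesssim\int s^{-2}\bar u_1z_1\lesssim\|\bar U\|_3\|Z\|_1,
\]
with constants independent of $\theta$. Also $s^{-7/2}\bar u_0+s^{-4}\bar M\le C(\bar U)/s$. Passing to the limit in \eqref{dpoint} in the sense of distributions, we get $\|\Lc Z(t)\|_1\le C(\bar U)\|Z(t)\|_1$. By uniqueness for the linear equation and Gronwall's inequality, $Z=0$. This proves the claim.

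It follows from \eqref{dM} and dominated convergence that $\int\sup_x(|\Delta M|+|\eta|)\,dt=o(\ell)$. Now \eqref{diff} and \eqref{boot} give
\[
\int\big(\|\Lc W\|_1+\|\Delta c\|_{L^\infty}\big)dt\le C(R)L^2a^2\ell+C(R)La\ell\,\sup_t\|s^{-2}\bar u_1\|_{L^2(0,\theta)}+o(\ell).
\]
The supremum is at most $a$ for small $\theta$, because the trajectory of $\bar U$ is compact in $X_3$. By Gronwall's inequality, the case $k=1$ of Lemma \ref{linear} holds for the operator $\Lc$ as well. Thus $\|W\|_{Y_1}\le C_1(R)(a+L^2a^2)\ell$ for small $\ell$. Take $L=4C_1(R)$ and then $a_0(R)$ small. Both bootstrap assumptions are improved, so $T_\ell=T$ and \eqref{shortest} holds.

Finally, $w_1^2\lesssim\|W\|_1\|W\|_2\to0$, while $\rho^{-1/2}\bar u_1\to0$ at both endpoints uniformly in $t$. Hence $\beta(U)\le\max(\beta(\bar U),C(R)a)+o(1)$.
\end{proof}

\subsection{The pulse}
Near the center the linearized equation becomes
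\begin{equation}\label{flat}
\Phi_{\tau\tau}-\Phi_{yy}+\frac{35}{4y^2}\Phi=0,\qquad y>0 .
\end{equation}
It says that $h=y^{-7/2}\Phi$ is a radial wave in $\Rm^{1+8}$. We take $h$ with smooth compactly supported data. Then $h$ is supported in $y\le|\tau|+C$, and the formula for the fundamental solution gives the classical bound
\begin{equation}\label{decay}
|\partial^jh|\lesssim(1+|\tau|)^{-7/2}\big(1+\big||\tau|-y\big|\big)^{-7/2-j}.
\end{equation}
In particular $I_0=\iint y^{-3}(|\Phi_\tau|+|\Phi_y|+|\Phi|/y)^2\,dy\,d\tau$ is finite.

The leading part of $\kappa$ near the center is the quadratic form
\[
Q[U](x)=\frac4{x^3}\int_0^x\Big(\chi^2+\Big(\psi_y-\frac{3\psi}{2y}\Big)^2+\frac{8\psi^2}{y^2}\Big)dy-\frac{16\psi^2}{x^4}.
\]
Let $k(\tau,y)=Q[(\Phi,\Phi_\tau)(\tau)](y)$, extended as an odd function of $y$. By \eqref{decay},
\begin{equation}\label{kdecay}
|k|+|k_y|\lesssim(1+|\tau|+|y|)^{-3}.
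\end{equation}
Set $I_\pm=\int_0^\infty k(\pm y,y)\,dy$. As we shall see, $I_-$ measures the compression of a light ray falling to the origin, and $I_+$ measures its stretching on the way out.

\begin{lemma}\label{sign}
One can choose $\Phi$ so that $I_->I_+\ge0$.
\end{lemma}

\begin{proof}
Let $b=y^2h$ and $M_0=\int_0^y\big(2y^3(b_\tau^2+b_y^2)+16yb^2\big)dy$, so that $k=2M_0/y^3-16b^2/y$. By \eqref{flat}, $\partial_\tau M_0=4y^3b_\tau b_y$. With $b_\pm(y)=b(\pm y,y)$ this gives
\begin{equation}\label{flux}
\frac d{dy}M_0(\pm y,y)=2y^3(b_\pm')^2+16yb_\pm^2 .
\end{equation}
Integrating by parts, we find $I_\pm=2\int_0^\infty y(b_\pm')^2dy\ge0$.

Take any nonzero $h$ and replace it by $h(\tau+L,y)$ with $L$ large. By \eqref{decay}, $I_+=O(L^{-10})$ and $\int yb_-^2=O(L^{-2})$. The function $b_-$ is supported in $y\le L$. The integral of \eqref{flux} with the minus sign is the conserved total energy, which is positive and independent of $L$. Hence $I_-\gtrsim L^{-2}$.
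\end{proof}

Fix such a $\Phi$ and put $\Phi_\ell=\ell^{3/2}\Phi(\tau/\ell,y/\ell)$. Let $\Psi_\ell(\tau,y)$ solve $\Psi_{\tau\tau}+H\Psi=0$ on $0<y<\pi/2$, with the same data as $\Phi_\ell$ at $\tau=0$. All frequencies are even integers, so $\Psi_\ell$ is $\pi$-periodic in $\tau$. Our pulse is
\[
V_\ell^0=(\Psi_\ell,\partial_\tau\Psi_\ell)\big|_{\tau=-\pi/4}.
\]
The linear flow preserves the norms $\|\cdot\|_k$. After multiplying $\Phi$ by a constant, we have $\|V_\ell^0\|_k\le\ell^{2-k}$ for $k=0,1,2,3$; for $k=0$ use $\|H^{-1/2}f\|\lesssim\|\rho f\|$. So $aV_\ell^0$ satisfies the hypotheses of Lemma \ref{short}. On bounded time intervals, Lemma \ref{linear} and H\"older's inequality give
\begin{equation}\label{small}
\|\Psi_\ell/\rho\|_{L^2_{\tau,y}}\le\|\rho^{-3/2}\Psi_\ell\|_{L^2_{\tau,y}}^{2/3}\|\Psi_\ell\|_{L^2_{\tau,y}}^{1/3}=O(\ell^{4/3}).
\end{equation}

For a pair $W=(\eta,\zeta)$, let $\|W\|_*$ be the space-time $L^2$ norm of $x^{-3/2}(|\eta_x|+|\eta|/x+|\zeta|)$ over $0<x<1/2$. We identify a wave with the pair formed by it and its time derivative. Then
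\begin{equation}\label{focus}
\|\Psi_\ell-\Phi_\ell\|_*\to0\qquad\text{on }|\tau|\le\pi/2 .
\end{equation}
Indeed, for $|\tau|\le3/2$ the function $q-35/(4y^2)$ is smooth on the support of $\Phi_\ell$, so the difference is $O(\ell)$ in $Y_2$ by Lemma \ref{linear}. At $\tau=\pm3/2$ both waves tend to zero in $X_2$ locally on $y<1$, by \eqref{decay}. Finite speed of propagation and Lemma \ref{linear} handle $\Psi_\ell$ for the remaining times, and \eqref{decay} handles $\Phi_\ell$.

\subsection{Adding one pulse}
Fix $n\ge2$, and let $T'=(n-1)\pi$ and $T=T'+1$. Given a solution on $[0,T]$, extend $c$ to an even $\pi$-periodic function of $x\in\Rm$. This unfolds the reflections at the center and at infinity. Since $|c_x|_1$ is bounded, $c_x$ is Lipschitz in $x$. Define $\xi(t,x)$ and the ray $X(t)$ by
\[
\xi_t=c\,\xi_x,\quad\xi(0,x)=x-\pi/4;\qquad X'=-c(t,X),\quad X(0)=\pi/4 .
\]
Then $\xi(t,X(t))=0$ and $\xi(t,x+\pi)=\xi(t,x)+\pi$. The function $\xi_x$ is positive and Lipschitz. We consider only solutions for which
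\begin{equation}\label{ray}
\max_{[0,T]}|X(t)-(\pi/4-t)|<1/10 .
\end{equation}
For them the ray passes through the center exactly $n$ times, at the moments $t_m$ given by $X(t_m)=-(m-1)\pi$, and $t_{n-1}<T'<t_n<T$. The compression factors at these moments are
\[
J_m=\xi_x(t_m,0)=e^{K_m},\qquad K_m=\int_0^{t_m}c_x(t,X(t))\,dt .
\]
Let $I=I_--I_+>0$.

\begin{prop}\label{step}
Let $\bar U$ be an $R$-background satisfying \eqref{ray}, let $t_m$ and $J_m$ refer to $\bar U$, and let $0<a\le a_0(R)$. For small $\ell$, the solution $U$ with $U(0)=\bar U(0)+aV_\ell^0$ exists on $[0,T]$ and satisfies \eqref{ray}. Moreover, $\sup_t\beta(U)<\beta_0/2$, $\|U(0)\|_2^2\le\|\bar U(0)\|_2^2+2a^2$, and
\begin{gather}
\Big|K_j(U)-K_j(\bar U)-a^2\Big(I_-J_j^3+I\sum_{m<j}J_m^3\Big)\Big|\le C(R)a^{5/2},\qquad j\le n,\label{incK}\\
\M_t(U)\le\M_t(\bar U)+a^2I_0\sum_{t_m<t}J_m^3+C(R)a^{5/2},\qquad t\in\{T',T\}.\label{incM}
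\end{gather}
\end{prop}

\begin{proof}
Existence and the bound on $\beta$ follow from Lemma \ref{short}. The bound on $\|U(0)\|_2$ holds because $V_\ell^0\rightharpoonup0$ in $X_2$. By \eqref{shortest} and Gronwall's inequality,
\begin{equation}\label{shift}
|X-\bar X|\le C(R)a^2\ell,
\end{equation}
so \eqref{ray} persists. The numbers $J_m$ and $c_m=\bar c(t_m,0)$ lie between $1/C(R)$ and $C(R)$. By \eqref{diff} and \eqref{shortest}, $|\Delta c|\le C(R)a^2+o(1)$.

\emph{The shape of the perturbation.} Use the function $\xi$ of the background to define
\[
\tau=\tfrac12\big(\xi(t,x)+\xi(t,-x)\big),\qquad y=\tfrac12\big(\xi(t,x)-\xi(t,-x)\big).
\]
This is a $C^1$ change of variables that preserves the lines $x=0$ and $x=\pi/2$. It satisfies $\tau_t=\bar cy_x$ and $y_t=\bar c\tau_x$. Let $V$ be the pair formed by $\Psi_\ell(\tau,y)$ and $\bar c^{-1}\partial_t[\Psi_\ell(\tau,y)]$. Then $V(0)=V_\ell^0$, and the chain rule gives
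\[
\Lc V=\Big(0,\ \bar c\,\big(q(x)-\xi_x(t,x)\xi_x(t,-x)q(y)\big)\Psi_\ell\Big).
\]
As $\xi_x$ is Lipschitz, the leading singularities cancel at both endpoints, and the coefficient of $\Psi_\ell$ is at most $C(\bar U)/\rho$ in absolute value. By \eqref{small}, $\int\|\Lc V\|_1dt=o(\ell)$. Lemma \ref{linear} and \eqref{shortest} therefore yield
\begin{equation}\label{WV}
\|W-aV\|_{Y_1}\le C(R)a^2\ell .
\end{equation}

The focal points $\tau\in\pi\mathbb Z$, $y=0$ are the points $(t_m,0)$. Linearize the change of variables at each of them, and set
\[
V^m(t,x)=(\Phi_\ell,\,J_m\partial_\tau\Phi_\ell)\big(J_mc_m(t-t_m),\,J_mx\big).
\]
Then $\|V-\sum_mV^m\|_*\to0$. Indeed, by \eqref{focus}, periodicity and the finiteness of $I_0$, the region outside the $L\ell$-neighborhoods of the focal points contributes arbitrarily little when $L$ is large. Inside these neighborhoods, the rescaled change of variables converges in $C^1$ to its linearization.

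On $x\ge a^{1/2}\ell$, use \eqref{WV} and the last term of the $Y_1$ norm with $a^{1/2}\ell$ in place of $\ell$. This bounds the $*$-norm of $W-aV$ there by $C(R)a^{3/2}$. On $x\le a^{1/2}\ell$, the $*$-norm of $W$ is at most $Ca^{1/2}\ell\|W\|_{Y_3}\le C(R)a^{3/2}$. The same bound holds there for $aV^m$, by \eqref{decay}. Hence, for small $\ell$,
\begin{equation}\label{shape}
\Big\|W-a\sum_mV^m\Big\|_*\le C(R)a^{3/2}.
\end{equation}

\emph{Proof of \eqref{incM}.} Split the integral defining $\M_t(U)$ at a small $x=\theta$. The outer part converges to that of $\bar U$. In the inner part, the contribution of $\bar U$ tends to zero with $\theta$. The $V^m$ concentrate at distinct points, and a change of variables shows that $c_m\|V^m\|_*^2\to I_0J_m^3$. Thus \eqref{incM} follows from \eqref{shape}.

\emph{Proof of \eqref{incK}.} We first claim that
\begin{equation}\label{shear}
\int_0^T\sup_{0<x<\pi/2}\Big|c_x-\bar c_x-a^2\sum_mc_mQ[V^m]\Big|\,dt\le C(R)a^{5/2}.
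\end{equation}
On $x\ge\theta$ the expression tends to zero uniformly, by \eqref{dM}, \eqref{dk} and \eqref{kdecay}. On $x\le\theta$, put $\langle U\rangle=\|s^{-3/2}u_1\|_{L^2(0,\theta)}$. Directly from \eqref{eqM}, \eqref{eqc} and the definition of $Q$,
\begin{gather*}
|\kappa-Q[U]|\lesssim\Big(\theta+\sup_{x\le\theta}\rho^{-1/2}u_1\Big)\langle U\rangle^2,\\
|Q[U]-Q[U']|\lesssim\langle U-U'\rangle\big(\langle U\rangle+\langle U'\rangle\big).
\end{gather*}
Choose $\theta\le a$ so small that $\langle\bar U\rangle\le a^2$ and $\rho^{-1/2}\bar u_1\le a$ on $x\le\theta$, for all $t$. Then $\bar c_x$ and $\kappa-Q[U]$ contribute at most $C(R)a^3$ to the integral. By \eqref{shape}, replacing $U$ by $a\sum V^m$ in $Q$ costs $C(R)a^{5/2}$. Dropping the cross terms, and replacing $c$ by $c_m$ in the $m$-th term, costs $C(R)a^4+o(1)$. This proves \eqref{shear}.

Now integrate $c_x$ along the ray $X$. By \eqref{shift}, the term $\bar c_x$ contributes $K_j(\bar U)+o(1)$. With $\tau'=J_mc_m(t-t_m)/\ell$ we have
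\[
c_mQ[V^m]\,dt=J_m^3\,k(\tau',J_mx/\ell)\,d\tau' .
\]
By \eqref{shift} again, on bounded intervals of $\tau'$ the ray satisfies
\[
J_m\big(X+(m-1)\pi\big)/\ell=-\tau'+O\big(C(R)a^2\big)+o(1).
\]
Recall that $k$ is odd in $y$ and obeys \eqref{kdecay}. Up to an error $C(R)a^2+o(1)$, the integral of $c_mQ[V^m]$ along the ray until its $j$-th passage is therefore $J_m^3(I_--I_+)$ if $m<j$, is $J_j^3I_-$ if $m=j$, and is zero if $m>j$. This gives \eqref{incK}.
\end{proof}

\subsection{The pump}
We now add many pulses. The goal is an arbitrarily large compression at the $n$-th passage, with a fixed bound on everything that happens before the time $T'$.

\begin{prop}\label{pump}
For every small $\eps$ there exist $n\le C\eps^{-2}$ and $R_0$ with the following property. For every $J_*$ there is a solution $\bar U$ on $[0,T]$ that satisfies \eqref{ray}, is an $R_0$-background on $[0,T']$, and has $\|\bar U(0)\|_2\le\eps/2$ and $J_n\ge J_*$.
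\end{prop}

\begin{proof}
The recursion \eqref{incK} is an Euler scheme, with step $a^2$, for the triangular system
\begin{equation}\label{ode}
\frac{dK_j}{d\mu}=I_-e^{3K_j}+I\sum_{m<j}e^{3K_m},\qquad K_j(0)=0 .
\end{equation}
Let $[0,\mu_j)$ be the maximal interval of existence for its first $j$ equations. We claim that $\mu_j\le2/(3Ij)$. The right-hand sides are increasing in all variables and $I_-\ge I$, so it is enough to check this with $I_-$ replaced by $I$. In that case put $K_0=0$, $\Gamma_0=3I\mu$ and $\Gamma_m=3(K_m-K_{m-1})$. Then $\Gamma_m'=e^{\Gamma_m}\Gamma_{m-1}'$, so
\[
\Gamma_{m-1}=1-e^{-\Gamma_m},\qquad\frac1{\Gamma_{m-1}}\ge\frac1{\Gamma_m}+\frac12 .
\]
Thus $1/\Gamma_0\ge j/2$ as long as $\Gamma_j$ is finite, which proves the claim.

Let $n$ be the first index with $\mu_n<\eps^2/8$. For small $\eps$ we have $2\le n\le C\eps^{-2}$, and $\mu_n<\mu_{n-1}$. So $K_1,\dots,K_{n-1}$ are bounded on $[0,\mu_n]$, while $K_n\to\infty$ as $\mu\to\mu_n$. Choose $\mu_*<\mu_n$ with $K_n(\mu_*)>1+\log J_*$, and set
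\[
R_0=T'+2+I_0\sum_{m<n}\int_0^{\mu_n}e^{3K_m}d\mu,\qquad R=T+2+I_0\sum_{m\le n}\int_0^{\mu_*}e^{3K_m}d\mu .
\]
Note that $R_0$ does not depend on $J_*$.

Let $a^2=\mu_*/N$ with $N$ large. Start from $U^0=0$, and obtain $U^{i+1}$ from $U^i$ by Proposition \ref{step}, each time with a sufficiently small $\ell$. We have $\|U^i(0)\|_2^2\le2ia^2\le\eps^2/4$ for $i\le N$. Suppose that $U^0,\dots,U^{i-1}$ are $R$-backgrounds. Then \eqref{incK} and the discrete Gronwall inequality give $K_j(U^i)=K_j(ia^2)+O(a^{1/2})$, with a constant independent of $i$ and $N$. Summing \eqref{incM}, we get
\[
\M_T(U^i)\le I_0\sum_{m\le n}\int_0^{\mu_*}e^{3K_m}d\mu+O(a^{1/2}),
\]
and the same bound for $\M_{T'}$ with the sum over $m<n$. For large $N$, therefore, $U^i$ is again an $R$-background, and the construction continues until $i=N$. Take $\bar U=U^N$.
\end{proof}

\subsection{The collapse}
Fix $f\in C_c^\infty(0,1)$ with $\int(f')^2=4$. Let $\Lambda$ be a large absolute constant, to be chosen below. Take $\bar U$ from Proposition \ref{pump}, and introduce its null coordinates
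\[
v=\frac{\xi(t,x)-(n-1)\pi}{2J_n},\qquad u=\frac{\xi(t,-x)-(n-1)\pi}{2J_n}.
\]
The last ingoing leg of the ray is $v=0$. It leaves the slice $t=T'$ at a point $x_0$ with $|x_0-\pi/4|<1/10$, and reaches the center at $u=v=0$. By Lemma \ref{apriori} on $[0,T']$,
\[
j_0:=v_x(T',x_0)\le C(R_0)/J_* .
\]
At the time $T'$ we place one more pulse just behind the ray:
\[
W^0=\Big(\eta,\ \eta_x-\frac{3\eta}{2\rho}\Big),\qquad\eta=\Lambda\ell^{3/2}f\big(j_0(x-x_0)/\ell\big).
\]
It satisfies the hypotheses of Lemma \ref{short}, with length $\ell/j_0$ and amplitude $a=C\Lambda j_0^{3/2}$. Apply that lemma on $[0,T']$ with $t_0=T'$. If $J_*$ is large enough in terms of $\Lambda$, $R_0$ and $\eps$, then for all small $\ell$ we get a solution $U$ on $[0,T']$ with
\[
U(T')=\bar U(T')+W^0,\qquad\|U(0)\|_2\le\eps/2+C(R_0)a\le\eps .
\]
From now on $\bar U$ is fixed. We show that, for small $\ell$, the development of $U(T')$ contains a trapped sphere.

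On the ball $x\le x_0$ the data agree with those of $\bar U$. So the development contains the part $\{t\ge T',\ v\le0\}$ of the background. We attach to it the portion of the strip
\[
0\le v\le\ell,\qquad u\le-\Lambda\ell
\]
that lies to the future of the slice. The coordinates $u,v$ keep their background values on the slice and on $v=0$, and are continued as null coordinates of the new metric.

Write the two-dimensional part of the metric as $-4\alpha\nu\,du\,dv$, where $r$ is the area radius ($r=\tan x$ in \eqref{metric}) and $\nu=-r_u$. Put $\Theta=r^{3/2}B_v$ and $\Xi=r^{3/2}B_u$. In these variables the double null form of \eqref{ein} (see \cite[Section 2]{Dold}, where the mass is $M/2$) gives
\begin{gather}
\begin{gathered}
r_v=\alpha\Big(1+r^2-\frac M{r^2}\Big),\qquad(\log\nu)_v=2\alpha\Big(r+\frac M{r^3}-\frac{P}r\Big),\qquad B_v=\frac{\Theta}{r^{3/2}},\\
M_v=2rr_vP+\frac{2\Theta^2}\alpha,\qquad\Xi_v=\frac{3\nu}{2r}\Theta-\frac{\alpha\nu P'}{2r^{1/2}},
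\end{gathered}\label{veq}\\
(\log\alpha)_u=-\frac{2\Xi^2}{\nu r^2},\qquad\Theta_u=-\frac{3r_v}{2r}\Xi-\frac{\alpha\nu P'}{2r^{1/2}}.\label{ueq}
\end{gather}
This is a semilinear hyperbolic system in diagonal form, and the remaining Einstein equations are constraints that propagate. Its solution continues as long as $\log r$, $\log\nu$, $\log\alpha$, $M$, $B$, $\Theta$, $\Xi$ stay bounded, and it depends continuously on the data in the uniform norm.

Now $\Delta$ denotes the difference from the background at the same $(u,v)$. All differences vanish on $v=0$. On the slice we have $\Theta=(\varphi+\chi)/(2v_x)$ and $\Xi=(\varphi-\chi)/(2u_x)$, while $r$, $r_v$, $\nu$ are unchanged. Hence on the slice
\[
\Delta\Theta=\Lambda\ell^{1/2}\big(f'(v/\ell)+o(1)\big),
\]
and all other differences are $O(\ell^{3/2})$, by \eqref{dM}.

At $u=v=0$ the background has $\bar r_v=\bar\nu=\bar\alpha=1$. By \eqref{hardy}, $\bar B=O(\bar r)$, $|\bar\Theta|+|\bar\Xi|=O(\bar r^{3/2})$ and $\bar M=O(\bar r^4)$. So there is $\theta\in(0,1/10)$, depending on $\bar U$, such that on the part $|u|\le\theta$ of the strip
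\begin{equation}\label{bg}
\bar\alpha,\ \bar\nu,\ \frac{\bar r}{|u|}\in[0.99,1.01],\qquad|\bar B|+\frac{|\bar\Theta|+|\bar\Xi|}{|u|^{1/2}}\le|u|^{1/2},\qquad\bar M\le|u|^3 .
\end{equation}
Let $\omega=\ell/|u|\le1/\Lambda$. We prove by continuity in $u$ that throughout the strip
\begin{equation}\label{bs}
\big|\Delta\Theta-\Lambda\ell^{1/2}f'(v/\ell)\big|\le\tfrac1{10}\Lambda\ell^{1/2},\qquad|\Delta\log\alpha|\le\Lambda^{1/2}\omega .
\end{equation}
Assume \eqref{bs} up to some value of $u$. There are two regions.

A) $|u|\ge\theta$. Here the constants may depend on $\bar U$ and $\Lambda$. Equations \eqref{veq} are integrated over an interval of length at most $\ell$, so the differences of $r,\nu,B,M,\Xi$ are $O(\ell^{3/2})$. Then \eqref{ueq} shows that $\Delta\log\alpha=O(\ell^{3/2})$, and that $\Delta\Theta$ differs from its value on the slice by $O(\ell)$. This improves \eqref{bs} for small $\ell$.

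B) $\Lambda\ell\le|u|\le\theta$. Here all implicit constants are absolute. For fixed $u$, regard \eqref{veq} as a system for $r/|u|$, $\log\nu$, $B$, $M/u^2$, $\Xi/|u|^{1/2}$ in the variable $v/|u|\in[0,\omega]$. By \eqref{bs}, the integrals in this variable of $|\Delta\Theta|/|u|^{1/2}$ and of its square are $O(\Lambda\omega^{3/2})$ and $O(\Lambda^2\omega^2)$. The first is $O(\Lambda^{-1/2})$ and the second is $O(1)$. So for large $\Lambda$ the rescaled unknowns stay bounded, and $r/|u|\in[0.9,1.1]$. Subtracting the background equations, we get
\[
\frac{|\Delta r|}{|u|}+|\Delta\log\nu|\lesssim\omega,\qquad\frac{|\Delta M|}{u^2}+|\Delta r_v|\lesssim\Lambda\omega,\qquad|\Delta B|+\frac{|\Delta\Xi|}{|u|^{1/2}}\lesssim\Lambda\omega^{3/2}.
\]
Insert these bounds and \eqref{bg} in \eqref{ueq}:
\[
|\partial_u\Delta\Theta|\lesssim\frac{\Lambda\ell^{3/2}}{u^2}+\frac{\Lambda\ell}{|u|},\qquad|\partial_u\Delta\log\alpha|\lesssim\frac{\Lambda^2\ell^3}{u^4}+\frac{\Lambda\ell^{3/2}}{u^2}+\frac\ell{|u|}.
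\]
Integrating in $u$ and adding the contribution of region A, we find that for small $\ell$ the left-hand sides in \eqref{bs} are at most $C\ell^{1/2}$ and $C\omega$. This improves \eqref{bs} if the absolute constant $\Lambda$ is large enough.

Thus the solution exists in the whole strip. On the segment $u=-\Lambda\ell$ we have $\alpha\le1.1$, and \eqref{bg}, \eqref{bs} give $\int_0^\ell\Theta^2dv\ge3\Lambda^2\ell^2$. By the equation for $M_v$, at the endpoint $v=\ell$ of this segment
\[
M\ge5\Lambda^2\ell^2-C\Lambda\ell^2\ge4\Lambda^2\ell^2,\qquad r\le1.1\Lambda\ell .
\]
Therefore $r_v=\alpha(1+r^2-M/r^2)<0$ and $r_u=-\nu<0$ there. The corresponding three-sphere is trapped.

It remains to replace $U(0)$ by a finite sum of normal modes. Fix $\ell$, and let $U^i(0)$ be the partial sums of the eigenfunction expansion of $U(0)$. They converge in $X_3$, and $\|U^i(0)\|_2\le\eps$. By (S), for large $i$ the solutions $U^i$ exist on $[0,T']$. By (S) again, the solutions with data $U^i(T')-W^0$ exist on $[T',T]$ and converge to $\bar U$. Since $W^0$ vanishes for $x\le x_0$, they describe the development of this ball for the data $U^i(T')$.

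Convergence in $X_1$ with a bound in $X_3$ implies locally uniform convergence of $\psi,\varphi,\chi,M,c,c_x$ in $0<x<\pi/2$. So the data for \eqref{veq}, \eqref{ueq}, on the slice and on the ingoing ray from $x_0$, converge uniformly. The strict inequalities $r_u<0$ and $r_v<0$ therefore persist for large $i$. Taking $U_0=U^i(0)$ completes the proof of Theorem \ref{th1}. \qed

\end{document}
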